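\documentclass[11pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage{microtype}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\pres}[2]{\left\langle #1\ \middle|\ #2\right\rangle}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1}}
\newcommand{\uu}{\mathrm u}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}

\title{\textbf{The Stallings--Swan Theorem for Restricted Lie Algebras}}
\author{Claude}
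\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a restricted Lie algebra over a perfect field is free if and
only if it has restricted cohomological dimension at most one and has no
toral element over the algebraic closure. This is the conjecture of
Mikhalev, Umirbaev and Zolotykh, with the corrections that it requires.
Allowing tori, we prove Zusmanovich's structure conjecture for finitely
generated algebras over algebraically closed fields. As an application, an
ordinary Lie algebra over a perfect field of positive characteristic has
cohomological dimension at most one exactly when its enveloping algebra is
a free associative algebra.
\end{abstract}

\section*{Introduction}

A group has cohomological dimension at most one when its augmentation ideal
is projective. By the theorem of Stallings and Swan \cite{Stallings,Swan},
such a group is free. Dunwoody \cite{Dunwoody} extended the theorem to
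groups with torsion. These results settle in dimension one the comparison
between homological algebra and presentations which, in dimension two,
leads to the problems of Whitehead and of Eilenberg and Ganea.

The same comparison can be made for Lie algebras. Mikhailov
\cite{Mikhailov} showed that in dimension two the Lie version of
Whitehead's question has a negative answer over every field. This paper is
about dimension one, over fields of characteristic \(p>0\).

Bourbaki asked whether Lie algebras of cohomological dimension one are free
\cite[Ch.~II, \S2, Exercise~9]{Bourbaki}. Feldman \cite{Feldman} proved
this for two-generator algebras. For \(p>2\), Mikhalev, Umirbaev and
Zolotykh found a counterexample, and they conjectured that the statement
becomes true for restricted Lie algebras \cite[Conjecture~2]{MUZ}.

As Zusmanovich \cite{Zusmanovich} explains, the conjecture has to be read
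with restricted cohomology. For a restricted Lie algebra \(L\) over \(k\),
let \(\cd L\) be the projective dimension of \(k\) over the restricted
enveloping algebra \(\uu(L)\). An element \(h\ne0\) with \(h^{[p]}=h\) is
called \emph{toral}. It spans an algebra with \(\cd=0\), so toral elements
play the role of torsion. We prove in Theorem~\ref{thm:main} that, over a
perfect field,
\[
 L\text{ is free}\quad\Longleftrightarrow\quad
 \cd L\le1\text{ and }L\otimes\bar k\text{ has no toral element}.
 \tag{0.1}
\]
There is no finiteness assumption on \(L\). The statement is false over
every imperfect field.

Zusmanovich \cite[\S4]{Zusmanovich} conjectured that every restricted Lie
algebra with \(\cd L=1\) is obtained from a free one by finitely many
semidirect products with finite-dimensional tori. His evidence concerns
finite-dimensional and abelian subalgebras. For \(L\) finitely generated
and \(k\) algebraically closed, Theorem~\ref{thm:tori} gives
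\[
 \cd L\le1\quad\Longleftrightarrow\quad
 L\cong(\cdots(F\rtimes kh_1)\rtimes\cdots)\rtimes kh_n,
 \quad F\text{ free},\ h_i\text{ toral}.
 \tag{0.2}
\]
Finite generation cannot be omitted here.

For an ordinary Lie algebra \(\mathfrak g\) over a perfect field of
characteristic \(p\), we deduce in Theorem~\ref{thm:ordinary} that
\[
 \cd\mathfrak g\le1\quad\Longleftrightarrow\quad
 U(\mathfrak g)\text{ is a free associative algebra},
 \tag{0.3}
\]
and we list all finitely generated \(\mathfrak g\) with this property. The
list contains non-free algebras also for \(p=2\), a case recorded as open
in \cite{Zusmanovich,Kuanyshov}.

A Lie algebra has no Cayley graph in which to choose minimal cuts. Our
proof imitates instead the tower proof of Papakyriakopoulos's sphere
theorem. Cocycles with values in \(\uu(L)\) replace spheres, and a bilinear
operation on cocycles measures their intersections. Cocycles without
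self-intersection give free splittings (Section~1). They exist in abundance
on a sufficiently deep subalgebra of finite codimension, which is therefore
free (Section~4). The main work is to come back down the tower (Sections~2
and~3). Tori are treated in Section~5.

\section{Cocycles}

Throughout, \(k\) is a perfect field of characteristic \(p>0\). The words
\emph{algebra}, \emph{subalgebra}, \emph{ideal}, \emph{module} and
\emph{free product} are meant in the restricted sense, and \(\gen Z\) is
the subalgebra generated by \(Z\). We write \(H=\uu(L)\), with coproduct
\(\Delta u=\sum u_{(1)}\otimes u_{(2)}\), counit \(\varepsilon\), and
augmentation ideal \(I=I_L\). The adjoint action is \(u\cdot x\). We use
the following standard facts.
\begin{enumerate}[label=(\alph*),itemsep=1pt]
\item For a subalgebra \(K\), the ring \(H\) is free over \(\uu(K)\) on
both sides, \(HK\cong H\otimes_{\uu(K)}I_K\), and \(HK\cap L=K\). The
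sub-bialgebras of \(H\) are the \(\uu(K)\). The left ideals that are
coideals are the \(HK\) \cite{Newman}.
\item The tensor product of a free module with any module is free. Hence
\(\cd L\le1\) if and only if \(H\) is hereditary, and this passes to
subalgebras and field extensions. In this case every projective module is
a direct sum of finitely generated ones \cite{Albrecht}.
\item Subalgebras of free algebras are free, and graded subalgebras have
homogeneous bases \cite{Witt,BKS}. A subalgebra of finite codimension in a
finitely generated algebra is finitely generated \cite{Kukin}.
\item The free algebra on \(X\) has enveloping algebra \(k\gen X\). Over
this ring submodules of free modules are free \cite{Cohn}. For finite
\(X\), every finitely presented module has a free submodule of finite
codimension \cite{Lewin}.
\end{enumerate}

Call \(L\) \emph{positive} if \(\cd L\le1\) and \(P\ne IP\) for every
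nonzero projective module \(P\). By (b) it suffices to test finitely
generated \(P\). Free algebras are positive. The next two lemmas give more
examples. The first is a variant of Quillen's argument for filtered rings
\cite[\S6]{Quillen}.

\begin{lemma}\label{lem:rank}
Let \(\mathfrak g\) be an ordinary Lie algebra and \(P\ne0\) a finitely
generated projective \(U(\mathfrak g)\)-module. Then
\(P\ne\mathfrak gP\).
\end{lemma}

\begin{proof}
Let \(\mathcal R\subset U(\mathfrak g)[\hbar]\) be the Rees ring of the PBW
filtration. It is a connected graded ring, and
\(\mathcal R/\hbar\) is a polynomial ring \(\mathcal S\). A finitely
presented graded \(\mathcal S\)-module is defined over finitely many
variables. So, as an \(\mathcal R\)-module, it is coherent and has a finite
resolution by finitely generated free modules. Coherent modules are closed
under extensions, kernels and cokernels. Filtering by powers of \(\hbar\),
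we see that every finitely generated graded submodule of
\((\mathcal R/\hbar^d)^n\) has such a resolution.

Write \(U(\mathfrak g)^n=P\oplus P'\), where the projection \(e\) onto
\(P\) has entries of degree at most \(d\). Put
\(\widetilde P=\mathcal R^n\cap P[\hbar]\), and define \(\widetilde P'\)
likewise. Then \(\widetilde P\oplus\widetilde P'\) is the kernel of
\(\hbar^de:\mathcal R^n\to(\mathcal R/\hbar^d)^n\). Hence the minimal
graded free resolution of \(\widetilde P\) is finite. Setting \(\hbar=1\)
shows that its Euler characteristic is \(\dim P/\mathfrak gP\). Setting
\(\hbar=0\) shows that it is the rank of the nonzero submodule
\(\gr P\subset\mathcal S^n\).
\end{proof}

Let \([L,L]\) be the linear span of the commutators, and put
\(L'=\gen{[L,L]}\). The quotient \(L_\ab=L/L'\) is a module over the
twisted polynomial ring \(k[\varphi]\), where \(\varphi\) acts as the
\(p\)-map. This ring is left and right Euclidean because \(k\) is perfect.
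A \emph{torus} is an abelian algebra on which \(\varphi\) is bijective and
locally finite.

\begin{lemma}\label{lem:ab}
Let \(\cd L\le1\).
\begin{enumerate}[label=\textup{(\roman*)},itemsep=1pt]
\item If \(x^{[p]}\in[L,L]\), then \(x=0\).
\item If \(L\) is finitely generated, \(L_\ab\) is the direct sum of a free
\(k[\varphi]\)-module and a finite-dimensional torus.
\item Let \(N\supset L'\) be an ideal such that \(N/L'\) is free over
\(k[\varphi]\). Let \(\mathfrak n\) be spanned by \([L,L]\) and lifts of a
basis of \(N/L'\). Then \(U(\mathfrak n)=\uu(N)\), and \(N\) is positive.
\end{enumerate}
\end{lemma}

\begin{proof}
For a linear form \(f\) on \(L\), give the Lie algebra \(L\times k\) the
\(p\)-map \((x,\alpha)\mapsto(x^{[p]},f(x)^p)\). Such extensions are
classified by the second restricted cohomology \cite{Hochschild}, so this
one splits. Thus there is a linear form \(\lambda\) with
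\(\lambda([L,L])=0\) and \(\lambda(x^{[p]})=f(x)^p\). This proves (i).

The \(p\)-map is semilinear modulo \([L,L]\). Since \(k\) is perfect, every
element of \(L'\) is \(y+v^{[p]}\) with \(y\in[L,L]\) and \(v\in L'\). If
\(x^{[p]}\) has this form, then \(x=v\) by (i). So \(\varphi\) is injective
on \(L_\ab\), which gives (ii).

For (iii), recall that \(U(\mathfrak n)=\uu(\widehat{\mathfrak n})\), where
\(\widehat{\mathfrak n}\) has as a basis the \(p^j\)-th powers of a basis
of \(\mathfrak n\). The map \(\widehat{\mathfrak n}\to N\) is onto. By the
freeness of \(N/L'\), its kernel lies in \(\widehat{[L,L]}\). A nonzero
element of the kernel has PBW degree \(p^j\) with \(j\ge1\). Write it as
\(y+v^p\), with \(y\in[L,L]\) and \(v\) of degree \(p^{j-1}\). By (i),
\(v\) is in the kernel too. Induction shows that the kernel is zero. Now
apply Lemma~\ref{lem:rank}.
\end{proof}

A \emph{cocycle} of \(L\) is an \(H\)-linear map \(c:I\to H\). We put
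\(c(1)=0\), so that \(c(uv)=uc(v)+\varepsilon(v)c(u)\). Cocycles form a
right \(H\)-module. For a free algebra of finite rank this module is free
on the Fox derivatives. By \(\ker c\) we mean the kernel in \(L\), which is
a subalgebra. We call \(c\) \emph{inner on} \(Z\subset L\) if there is
\(u\in H\) with \(c(y)=yu\) for all \(y\in Z\), and \emph{inner} if this
holds for \(Z=L\). The product rule gives
\[
 c(u\cdot z)=u\,c(z)-\sum(u_{(1)}\cdot z)\,c(u_{(2)})\qquad(z\in L),
 \tag{1.1}
\]
\[
 (1\otimes c)\Delta(uv)=
 \bigl((1\otimes c)\Delta u\bigr)(v\otimes1)
 +\Delta(u)\,(1\otimes c)\Delta v.
 \tag{1.2}
\]
If \(K\) is the common kernel of a set \(\mathcal C\) of cocycles, then
\[
 \uu(K)=\{v\in H\mid(1\otimes c)\Delta v=0\text{ for all }c\in\mathcal C\}.
 \tag{1.3}
\]
Indeed, the right side is the largest subcoalgebra killed by
\(\mathcal C\). It is a subring by (1.2), and its space of primitive
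elements is \(K\).

A subalgebra \(K\) is \emph{closed} if \(I/HK\) is projective. It is then
the common kernel of the cocycles that vanish on it.

\begin{lemma}\label{lem:closure}
Let \(L\) be positive, \(K\) closed and \(Z\subset L\) finite. Let
\(K_1\) be the common kernel of the cocycles vanishing on \(K\cup Z\).
Then \(K_1\) is closed and \(HK_1/HK\) is finitely generated.
\end{lemma}

We call \(K_1\) the \emph{closure} of \(K\cup Z\).

\begin{proof}
By (b), \(I/(HK+HZ)\) is the direct sum of a finitely generated module and
a projective one. A nonzero map to \(H\) splits off a projective summand.
By positivity this can be done to a finitely generated module only
finitely often. So \(I/(HK+HZ)=B\oplus P\), with \(P\) projective, \(B\)
finitely generated and \(\Hom(B,H)=0\).

The preimage \(\mathfrak a\subset I\) of \(B\) is the common kernel in
\(I\) of our cocycles. Put \(M=H/\mathfrak a\). The map
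\(\Delta:H\to M\otimes M\) kills \(HK+HZ\). It sends \(B\) into
\(\ker(\varepsilon\otimes\varepsilon)\), which is projective by (b), so it
kills \(B\). Hence \(\mathfrak a\) is a coideal, and
\(\mathfrak a=HK_1\).
\end{proof}

The \emph{intersection} of two cocycles is the map
\[
 \omega(c,d)=(1\otimes d)\Delta c+(c\otimes1)\Delta d-(c\otimes d)\Delta
 :\ I\longrightarrow H\otimes H.
 \tag{1.4}
\]
It is \(H\)-linear for the diagonal action. To see this, evaluate at
\(xv\) with \(x\in L\), \(v\in I\). The first two terms fail to be linear
by \(c(v)\otimes d(x)\) and \(c(x)\otimes d(v)\), and
\((c\otimes d)\Delta\) fails by the sum of these. The last term of (1.4)
vanishes on \(L\). If \(y\in L\) and \(c(y)=yu\), then
\[
 \omega(c,c)(y)=\Delta(y)\bigl((1\otimes c+c\otimes1)\Delta u
 +u\otimes u\bigr).
 \tag{1.5}
\]
We call \(c\) \emph{flat} if \(\omega(c,c)=0\). The next lemma integrates a
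flat cocycle to an automorphism without using exponentials.

\begin{lemma}\label{lem:flat}
Let \(c\) be a flat cocycle of \(L\), let \(K=\ker c\), and let
\(\gen t\) be free of rank one.
\begin{enumerate}[label=\textup{(\roman*)},itemsep=1pt]
\item There is an automorphism \(\theta\) of \(L*\gen t\), fixing \(t\),
such that \(\theta(x)=x-c(x)\cdot t\) whenever \(x\in L\) and
\(c(x)\in\uu(K)\).
\item If \(L\) is free, \(0\ne y\in L\) and \(c(y)=yu\), then \(u=0\).
\item If \(K\) is free, then \(L\) is free.
\end{enumerate}
\end{lemma}

\begin{proof}
Grade \(L^+=L*\gen t\) and \(H^+=\uu(L^+)\) by the degree in \(t\). Extend
\(c\) by \(c(t)=0\). Let \(\partial\) be the cocycle with
\(\partial(L)=0\), \(\partial(t)=1\), and put \(c^+=c+\partial\). Then
\(c^+\) is flat, since \(\omega(c^+,c^+)\) vanishes on \(L\) and on \(t\).
Let \(\mathfrak a\) be the kernel of \((\varepsilon,c^+):H^+\to k\oplus
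H^+\). By flatness \((c^+\otimes c^+)\Delta\) kills \(\mathfrak a\). So
\(\mathfrak a\) is a coideal, and \(\mathfrak a=H^+K^+\) with
\(K^+=\ker c^+\).

(i) The augmentation ideal is \(\mathfrak a\oplus H^+t\), so \(K^+\) and
\(t\) generate \(L^+\). Hence the retraction \(L^+\to L\) maps \(K^+\) onto
\(L\). The lowest component of an element of \(K^+\) is killed by
\(\partial\), so it lies in \(L\). Thus \(K^+\to L\) is an isomorphism. Let
\(\theta\) be its inverse, extended by \(\theta(t)=t\). It is onto and
preserves lowest components, so it is an automorphism. If
\(c(x)\in\uu(K)\), then \(x-c(x)\cdot t\in K^+\) by (1.1).

(ii) The ring \(H\otimes H\) is a domain. So (1.5) and flatness give
\((c^+\otimes c^+)\Delta(1-ut)=u\otimes u\). This says that \(1-ut\) is
group-like in the connected coalgebra \(H^+/\mathfrak a\). Hence
\(ut\in\mathfrak a\), and \(u=0\).

(iii) Let \(g\) be the highest component of an element of \(K^+\), say of
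degree \(n\). Then \(c(g)=0\). For a new variable \(t'\), the formula
\(D(v)=\sum(c(v_{(1)})\cdot t')v_{(2)}\) defines a derivation from \(H^+\)
to \(H^+*k[t']\), and \(D(g)=0\). The degree \(n\) part of \(H^+\) is
\(HtH\cdots tH=H^{\otimes(n+1)}\). On it the \(n+1\) terms of the Leibniz
rule are independent, since \(t'\) stands in different places. By (1.3) the
kernel of \(D\) on \(H\) is \(\uu(K)\). So \(g\) lies in the free algebra
\(K*\gen t\).

Now take the highest component of \(g\) for word length in a basis of
\(K\). These leading forms span a bigraded subalgebra of \(K*\gen t\),
which has a homogeneous basis. The bidegrees are well ordered
lexicographically, so lifts of this basis generate \(K^+\). A relation
among the lifts would give one among their leading forms. Hence
\(K^+\cong L\) is free.
\end{proof}

\section{Splittings of free algebras}

In this section \(G\) is free of finite rank, \(U=\uu(G)\), and
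\(Z_1,\ldots,Z_s\) are finite nonempty sets of nonzero elements of \(G\).
The family is \emph{indecomposable} if there is no splitting
\(G=G^1*G^2\), with nonzero factors, such that each \(Z_i\) lies in a
factor. For \(s=1\), the next proposition and its corollary are forms of
the rank theorem of Mikhalev and Zolotykh \cite{MZ}. We need \(s>1\) to
handle Galois conjugates.

\begin{proposition}\label{prop:split}
If the family is indecomposable, then a cocycle that is inner on each
\(Z_i\) is inner.
\end{proposition}

\begin{proof}
The letter \(y\) ranges over \(\bigcup Z_i\). A basis of \(G\) with
positive real weights grades \(U\) and the module of cocycles. Let
\(\bar y\) be the highest component of \(y\). Call the weighted basis
\emph{taut} if no nonzero cocycle kills all \(\bar y\).

\step{1. A taut basis exists.}
Fix a large \(d\). Consider the weighted bases in which all weights are at
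least \(1\) and all \(y\) have degree at most \(d\). The words occurring in
the \(y\) then have length at most \(d\), so only finitely many sets of
words are possible. By indecomposability every letter occurs, so each set
allows a compact polytope of weights. Hence we can maximize the sum of the
weights.

Suppose a maximizing basis is not taut. The closure \(S\) of the
\(\bar y\) is a proper graded subalgebra, and \(US\) is a direct summand of
\(I\). So \(I_S/I_S^2\) embeds in \(I/I^2\), and \(S\) is generated by a
proper part of a homogeneous basis of \(G\). This basis has the same
weights. We can slightly increase the weight of a letter outside \(S\), a
contradiction.

\step{2. The leading forms in a taut basis.}
Let \(\mathcal K\) be the module of tuples \((c,u_1,\ldots,u_s)\) with
\(c(\bar y)=\bar yu_i\) for \(y\in Z_i\). It is the kernel of a graded map
of free right modules, hence a direct summand of the source. So it is
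generated in degrees \(\le0\). In negative degrees all \(u_i\) vanish, and
then \(c=0\) by tautness. Thus \(\mathcal K\) is generated by its degree
zero part \(\mathcal A\), which embeds in \(k^s\).

The cocycles in \(\mathcal A\) are endomorphisms of \(I\), and composition
makes \(\mathcal A\) a unital subring of \(k^s\). So it is spanned by
orthogonal idempotents \(e_1,\ldots,e_r\), corresponding to a partition of
\(\{1,\ldots,s\}\). Let \(G_j\) be the closure of the \(\bar y\) belonging
to the \(j\)-th part. Then \(UG_j\) is a direct summand of \(e_jI\). The
sum of the \(UG_j\) is a summand of \(I\) containing all \(\bar y\), so it
equals \(I\). Therefore
\[
 UG_j=e_jI,\qquad G=G_1*\cdots*G_r.
 \tag{2.1}
\]

Suppose \(r=1\), so that \(\mathcal K\) consists of inner cocycles. Let
\(c\) be inner on each \(Z_i\). Subtracting an inner cocycle, assume
\(c(Z_1)=0\). The highest component of \(c\) gives an element of
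\(\mathcal K\) with \(u_1=0\). Hence \(c=0\), as required. So choose a taut
basis with \(r\) minimal, and suppose that \(r\ge2\).

\step{3. Varying the weights.}
Take a homogeneous basis adapted to (2.1). Let \(P_y\) be \(\bar y\),
regarded as a polynomial in its letters. \emph{Mark} the letters of
\(G_r\), and multiply their weights by \(\lambda\ge1\). We claim that for
every \(\lambda\) there is a basis, indexed by the same letters, in which
the leading form of each \(y\) is still \(P_y\).

Let \(\beta\) be the grading by the total original weight of the marked
letters. A basis that works for \(\lambda\) also works for slightly larger
values. It first fails at a value \(\lambda_1\) where the leading forms
become
\[
 y'=P_y+\text{terms of larger }\beta\text{-degree}.
\]
New terms appear only if \(P_y\) is unmarked. They satisfy
\(b_0+\lambda_1b_1=\deg P_y\), where \(b_0\ge0\) and \(b_1>0\) are sums of
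original weights. So \(\lambda_1\) lies in a fixed finite set, and it
suffices to repair the basis at \(\lambda_1\).

If a cocycle kills all \(y'\), its lowest \(\beta\)-component kills all
\(P_y\). So the basis is taut at \(\lambda_1\), and Step~2 gives
\(\mathcal A'\), \(e_j'\), \(G_j'\). For the same reason an element of
\(\mathcal A'\) has no component of negative \(\beta\)-degree, and its
component of degree zero lies in \(\mathcal A\). Hence
\(\mathcal A'\subset\mathcal A\) in \(k^s\). By minimality they are equal,
and \(e_j'-e_j\) raises \(\beta\).

The lowest \(\beta\)-components of elements of \(e_j'I\) therefore lie in
\(e_jI\). Summing over \(j\) shows that these spaces have equal dimensions
in each weight. By (2.1) and PBW, so do \(G_j'\) and \(G_j\). On \(G_j\)
the weight determines \(\beta\). So in each weight, taking the lowest
\(\beta\)-component is a linear isomorphism \(G_j'\to G_j\). Lift each
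letter \(x\in G_j\) to \(x'\in G_j'\). The substitution \(x\mapsto x'\) is
unitriangular, hence an automorphism. The elements \(y'\) and \(P_y(x')\)
of \(G_j'\) have the same lowest component, so they are equal. This proves
the claim.

\step{4. The contradiction.}
For large \(\lambda\), the \(y\) with \(P_y\) unmarked involve no marked
letter. Starting from this basis and these weights, repeat Step~3 with the
letters of \(G_1,\ldots,G_{r-1}\) marked instead. The leading forms of the
elements just mentioned now never change. So \(G_j'=G_j\) for \(j<r\), and
the letters of these factors are never replaced. In the end the remaining
\(y\) involve only the letters of the last factor. The family is
decomposable, a contradiction.
\end{proof}

\begin{corollary}\label{cor:factor}
A closed subalgebra \(K\) of \(G\) is a free factor.
\end{corollary}

\begin{proof}
We may assume \(K\ne0\). Since \(UK\) is a summand of \(I\), the algebra
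\(K\) is finitely generated. Let \(S\supset K\) be a free factor of least
rank. By the proposition, no nonzero cocycle of \(S\) kills \(K\). So the
projective module \(I_S/\uu(S)K\subset I/UK\) is zero.
\end{proof}

\begin{corollary}\label{cor:straight}
Let \(K\) be generated by a subset of \(Z_1\). Let \(c\) be a cocycle with
\(c(K)=0\) and \(c(Z_1)\subset\uu(K)\), which is inner on each of
\(Z_2,\ldots,Z_s\). Then some flat cocycle agrees with \(c\) on \(Z_1\) and
vanishes on \(Z_2,\ldots,Z_s\).
\end{corollary}

\begin{proof}
Write \(G=S*S^1\), with \(Z_1\subset S\), each \(Z_i\) in a factor, and
\(S\) of least rank. Restrict \(c\) to \(S\) and compose with the
retraction \(U\to\uu(S)\). Call the result \(c'\). Decompose
\(\omega(c',c')\) along a basis of the free module
\(\uu(S)\otimes\uu(S)\). Its coordinates are cocycles that vanish on
\(Z_1\). By (1.5) they are inner on each \(Z_i\subset S\). So they are zero
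by the proposition, and \(c'\) is flat. By Lemma~\ref{lem:flat}(ii), \(c'\)
kills those \(Z_i\), \(i\ge2\), that lie in \(S\). Extend it by zero on
\(S^1\).
\end{proof}

\section{Linear extensions}

Let \(F\) be free of finite rank and \(U=\uu(F)\). Let \(m\) be an
\(r\times q\) matrix over \(U\) with left independent rows, and let
\(a\in F^r\). We call
\[
 L=\pres{F,z_1,\ldots,z_q}{\rho=m\cdot z-a}
 \tag{3.1}
\]
a \emph{linear extension} of \(F\) by the module \(Q=U^q/U^rm\). Here
\(\rho\) is a column of \(r\) elements of the free algebra
\(G=F*\gen{z_1,\ldots,z_q}\).

The relations define an extension of \(F\)-modules
\(0\to F\to\widetilde Q\to Q\to0\), and \(L\) is universal among algebras
under \(F\) that receive a compatible module map from \(\widetilde Q\). So
any finite free resolution of \(Q\) of length one can be used in (3.1).

Let \(\bar E\) be the bimodule \(Q\otimes U\), with diagonal left action.
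It is free on each side.

\begin{lemma}\label{lem:pbw}
The filtration of \(H=\uu(L)\) by degree in the \(z_j\) has
\(\gr_0H=U\) and \(\gr_nH=\bar E^{\otimes_Un}\). In particular \(F\) embeds
in \(L\).
\end{lemma}

\begin{proof}
Multiplication \((u\cdot z_j)\otimes v\mapsto(u\cdot z_j)v\) identifies
\(U^q\otimes U\) with \(\sum Uz_jU\). So the bimodule
\(E=(U\oplus\sum Uz_jU)/U\rho U\) contains \(U\), with quotient
\(\bar E\). Put \(V_0=U\) and \(V_1=E\). Let \(V_n\) be the quotient of
\(E\otimes_UV_{n-1}\) by the elements \(e\otimes v-1\otimes ev\), where
\(v\in V_{n-2}\) and \(ev\in V_{n-1}\) is the class of \(e\otimes v\).
These elements are the image of a map from \(\bar E\otimes_UV_{n-2}\),
whose composite to \(\bar E\otimes_UV_{n-1}\) is injective by induction.
So \(V_{n-1}\) embeds in \(V_n\) with quotient \(\bar E^{\otimes n}\). The
union of the \(V_n\) is an \(H\)-module. Acting on \(1\in V_0\) inverts the
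natural surjection \(\bar E^{\otimes n}\to\gr_nH\).
\end{proof}

For a cocycle \(c\) of an algebra \(K\), let \(M_c=k\oplus\uu(K)\) be the
module with \(x(\alpha,v)=(0,\alpha c(x)+xv)\). The projection
\(M_c\to k\) splits exactly when \(c\) is inner. We say that \(c\)
\emph{annihilates} a module \(Q\) if \(Q\otimes M_c\to Q\) splits. If \(Q\)
has generators \(z\) and relation matrix \(m\), this means that
\[
 \kappa(c)=\sum m_{(1)}z\otimes c(m_{(2)})
 \quad\text{lies in}\quad m\,(Q\otimes\uu(K))^q.
 \tag{3.2}
\]

Now suppose that the relations (3.1) come in blocks
\(\rho_i=m_i\cdot z^{(i)}-a_i\), \(1\le i\le s\), with disjoint sets of
variables. Suppose that \(m_i\) is an \(r_i\times q_i\) matrix over
\(U_i=\uu(K_i)\), where \(0\ne K_i\subset F\) is finitely generated. Let
\(Q_i\) be the \(U_i\)-module presented by \(m_i\).

Let \(W\) be the module of cocycles of \(F\), and let \(C\subset W\)
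consist of those that are inner on every \(K_i\). It is isomorphic to the
kernel of a map of free modules of finite rank, so it is finitely
generated. If \(c\in C\) and \(c(y)=yu_i\) on \(K_i\), let \(o(c)\) be the
column with blocks \(a_iu_i-c(a_i)\). Define right modules of columns
\[
 \Xi=mU^q+o(C)\subset U^r,\qquad \Xi_i=\Xi\cap U_i^{r_i},
\]
where \(U_i^{r_i}\) sits in the \(i\)-th block. If \(\xi=mb+o(c)\), extend
\(c\) to \(G\) by \(c(z^{(i)})=z^{(i)}u_i+b_i\). Then
\[
 c(y)=yu_i\quad(y\in K_i),\qquad c(\rho_i)=\rho_iu_i+\xi_i.
 \tag{3.3}
\]
The next lemma is modelled on the controllability test of linear control
theory.

\begin{lemma}\label{lem:control}
Suppose that \(\cd L\le1\) and \(\Xi_i=m_iU_i^{q_i}\) for all \(i\). Then
some \(Q_i\) is annihilated by a non-inner cocycle of \(K_i\).
\end{lemma}

\begin{proof}
Suppose not. Each \(K_i\) has non-inner cocycles, so
\(Y_i=U_i^{r_i}/m_iU_i^{q_i}\) is nonzero by (3.2). By assumption \(Y_i\)
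embeds in \(Y=U^r/\Xi\).

The Fox matrix of \(\rho\) presents \(I_L\) over \(H\). By (1.1) its
\(z\)-block is \(m\). Since \(H\) is free over \(U\), its rows are
independent. Since \(I_L\) is projective, its columns therefore span
\(H^r\). Divide by \(\Xi H\). By (3.3) we obtain a surjection
\[
 \Psi:(W/C)\otimes_UH\longrightarrow Y\otimes_UH,\qquad c\longmapsto
 c(\rho),
\]
where \(c\) is extended by \(c(z)=0\). It raises the degree in \(z\) by at
most one.

We have \(\bar E=\bigoplus_iU\otimes_{U_i}(Q_i\otimes U)\), and
\(Q_i\otimes U\) is a free left \(U_i\)-module. By (1.1), the leading part
of \(\Psi\) is, up to sign, the composite
\[
 W/C\xrightarrow{\ \kappa\ }\bigoplus_iY_i\otimes_{U_i}(Q_i\otimes U)
 \hookrightarrow\bigoplus_iY\otimes_{U_i}(Q_i\otimes U)
 =Y\otimes_U\bar E.
\]
Expand \(c|_{K_i}\) along a basis of \(U\) as a left \(U_i\)-module. If
\(\kappa(c)=0\), each coordinate annihilates \(Q_i\) by (3.2), so it is
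inner. Then \(c\in C\). Thus the leading part is injective, and it remains
so after tensoring with the free module \(\bar E^{\otimes n}\). By
Lemma~\ref{lem:pbw}, \(\Psi\) raises the degree of every nonzero element by
exactly one. Its image then misses the nonzero elements of \(Y\otimes1\), a
contradiction.
\end{proof}

Say that a \(U\)-module has \emph{type at most \(n\)} if it is isomorphic
to
\[
 (U\otimes k')\otimes_{\uu(K)}Q',
 \tag{3.4}
\]
where \(k'/k\) is finite, \(K\subset F\otimes k'\) is a \(k'\)-subalgebra
of rank at most \(n\), and \(Q'\) is a finitely presented
\(\uu(K)\)-module. Modules of type zero are free.

\begin{lemma}\label{lem:hopf}
Let \(F\) have rank \(n\). A finitely presented module \(Q\) annihilated by
a non-inner cocycle \(c\) has a finite filtration with quotients of type at
most \(n-1\).
\end{lemma}

\begin{proof}
After splitting off free summands we may assume that \(Q\ne0\) and
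\(\Hom(Q,U)=0\).

\step{1. A bound.}
Consider modules \(M\) with a surjection \(\varepsilon:M\to k\) whose
kernel \(M^+\) is free, such that \(Q\otimes M\to Q\) has a section
\(\sigma\). The section is unique because \(Q\otimes M^+\) is free. The
coefficients \((f\otimes1)\sigma(x)\), for \(f\in Q^*\) and \(x\in Q\),
span a submodule of \(M\) with the same properties. Call \(M\)
\emph{reduced} if they span \(M\).

Let \(Q\) have \(e\) generators and a free submodule \(Q^0\) of codimension
\(d\). The coefficients with \(f(Q^0)=0\) span a submodule \(M'\) with at
most \(de\) generators. The induced map \(Q\to Q\otimes(M/M')\) lands in
the free module \(Q^0\otimes(M/M')\), so it is zero. If \(M\) is reduced,
it follows that \(M=M'\). So the rank of \(M^+\) is bounded.

\step{2. A coalgebra.}
Among the reduced modules that map to \(M_c\) over \(k\), choose \(M\) with
\(M^+\) of maximal rank. The module \(M\otimes M\) has the section
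\((\sigma\otimes1)\sigma\). Let \(M_2\) be the span of its coefficients.
The two projections \(M_2\to M\) carry this section to \(\sigma\), so they
coincide and are onto. By maximality the surjection of free modules
\(M_2^+\to M^+\) is bijective. We obtain a module map
\(\Delta:M\to M\otimes M\) with counit \(\varepsilon\) and
\((1\otimes\Delta)\sigma=(\sigma\otimes1)\sigma\). It is coassociative
because the coefficients span \(M\). It is cocommutative because sections
are unique. Thus \(Q\) is a comodule over \(M\), and all structure maps are
\(U\)-linear.

\step{3. Induced modules.}
The module \(Q\) is generated by a finite-dimensional subcomodule. A
composition series of the latter gives a filtration of \(Q\) in which each
nonzero quotient \(N\) is generated by a simple subcomodule \(V\).

Suppose first that \(V=kv\). Then \(\sigma(v)=v\otimes g\) with \(g\)
group-like. The annihilator of \(g\) is a left ideal and a coideal, so it
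is \(UK\) for a subalgebra \(K\). The module \(I/UK\) embeds in \(M^+\), so
it is free. It is nonzero, since otherwise the image of \(g\) would split
\(M_c\to k\). Hence \(K\) has rank less than \(n\).

Every \(x\in N_0=\uu(K)v\) satisfies \(\sigma(x)=x\otimes g\). So the
surjection \(U\otimes_{\uu(K)}N_0\to N\) is a map of comodules. By PBW its
source is the cofree comodule \((U/UK)\otimes N_0\) over the connected
coalgebra \(Ug\). Every nonzero subcomodule meets \(N_0\), so the map is
bijective. The module \(N_0\) is finitely presented because \(N\) is.

In general \(V\) is one-dimensional over a residue field \(k'\) of the
commutative ring \(M^*\), and \(k'/k\) is finite and separable. Over a
Galois closure, \(V\) splits into conjugate lines with distinct
group-likes. Each line generates an induced module as above. These modules
are comodules over distinct connected components of \(M\), so their sum is
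direct. By Galois descent \(N\) is isomorphic to the \(k'\)-form of one of
them, which has the form (3.4).
\end{proof}

\begin{theorem}\label{thm:linear}
A linear extension \(L\) with \(\cd L\le1\) is free.
\end{theorem}

\begin{proof}
We prove by induction on \(n\) that this holds whenever \(Q\) has a finite
filtration with quotients of type at most \(n\). That suffices, since the
type of \(Q\) is at most the rank of \(F\).

\step{1. Reduction to one quotient.}
Let \(Q_0\subset Q\) be finitely generated, and choose \(m\) block
triangular. The first block defines a linear extension \(L_0\) of \(F\) by
\(Q_0\). The second block presents \(L\) over \(L_0\) as in (3.1), with
module \(\uu(L_0)\otimes_U(Q/Q_0)\). The proof of Lemma~\ref{lem:pbw} did
not use the freeness of the base. So \(L_0\) embeds in \(L\), and
\(\cd L_0\le1\). We may therefore treat the quotients of the filtration one
at a time, and assume that \(Q\) is the module (3.4). If \(K=0\), then
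\(Q\) and \(L\) are free. Let \(K\ne0\).

\step{2. Conjugate blocks.}
Choose a relation matrix \(m'\) for \(Q'\) with independent rows. Take for
\(m\) the matrix obtained from it by restriction of scalars. Let \(\ell/k\)
be a Galois closure of \(k'\). Over \(\ell\) the relations split into
blocks, with the conjugates \(K_i\) of \(K\) and \(m_i\) of \(m'\). The
Galois group permutes the blocks transitively.

The module \(U_i^{r_i}/\Xi_i\) embeds in a finitely presented right module
over \(U\otimes\ell\). By (d) it has a free \(U_i\)-submodule of finite
codimension, so it is finitely presented. Hence \(\Xi_i\) is finitely
generated. Since \(\Xi\) is Galois stable, there is a finite matrix \(b'\)
over \(\uu(K)\) whose \(i\)-th conjugate has columns generating \(\Xi_i\).
Let \(b\) be its restriction of scalars. The entries of \(b\) lie in
\(\uu(\widehat K)\), where \(\widehat K\subset F\) is the \(k\)-form of
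\(\gen{K_1,\ldots,K_s}\).

\step{3. Adding variables.}
Let \(\xi\in\Xi_i\), and take the cocycle (3.3). Subtracting an inner
cocycle, assume \(u_i=0\). It then kills \(K_i\) and sends \(\rho_i\) to
\(\xi\). For \(j\ne i\), it is inner on the set consisting of a basis of
\(K_j\) and the entries of \(\rho_j\). By Corollary~\ref{cor:straight},
there is a cocycle of \(G\otimes\ell\) that kills \(\widehat K\) and sends
\(\rho\) to \(\xi\).

Each column of \(b\) is an \(\ell\)-linear combination of such \(\xi\).
Applying a \(k\)-linear retraction \(\ell\to k\), we see that it equals
\(c(\rho)\) for a cocycle \(c\) of \(G\) with \(c(\widehat K)=0\). By
Corollary~\ref{cor:straight} with \(s=1\), we may take \(c\) flat. Add a
free variable for each column and compose the automorphisms of
Lemma~\ref{lem:flat}(i). They fix \(\widehat K\) and the new variables, so
\[
 L*\gen{t_1,\ldots,t_e}\ \cong\
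 L^+=\pres{F,z,t}{m\cdot z-b\cdot t-a}.
\]

\step{4. Lowering the type.}
The algebra \(L^+\) is a linear extension of \(F\) with \(\cd L^+\le1\).
Its module has the form (3.4), with \(Q'\) replaced by the module \(Q''\)
presented by \((m'\mid-b')\). The new columns lie in \(\Xi\), so \(\Xi\)
has not changed. Thus Lemma~\ref{lem:control} applies to
\(L^+\otimes\ell\). Condition (3.2) is linear in \(c\), so \(Q''\) is
annihilated by a non-inner cocycle already over \(k'\). Apply
Lemma~\ref{lem:hopf} to \(K\) and \(Q''\). It shows that the module of
\(L^+\) has a finite filtration with quotients of type at most \(n-1\). By
induction \(L^+\) is free, and so is its subalgebra \(L\).
\end{proof}

Linear extensions arise from the following version of the Bieri--Strebel
decomposition \cite{BS}. For ordinary Lie algebras, compare
\cite{Wasserman}.

\begin{corollary}\label{cor:descent}
Let \(L\) be finitely presented with \(\cd L\le1\). Suppose that
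\(L=A\oplus\gen t\) as a vector space, where \(A\) is a locally free
subalgebra, \(\gen t\) is free of rank one, and \([A,t]\subset A+kt\). Then
\(L\) is free.
\end{corollary}

\begin{proof}
For \(y\in A\), write \([y,t]=\alpha(y)t+\delta y\) with
\(\delta y\in A\). Choose a finite \(X\subset A\) such that
\(X\cup\{t\}\) generates \(L\). Let \(\Phi\) be free on \(X\cup\{t\}\), and
define \(\delta^ix\in\Phi\) by the same formulas as in \(L\). These
elements generate a subalgebra \(\Phi_0\) with
\([\Phi_0,t]\subset\Phi_0+kt\). So \(\Phi_0+\gen t\) is a subalgebra, and
it equals \(\Phi\). Since \(\Phi_0\) maps into \(A\), all relators lie in
\(\Phi_0\). Choose \(n\) such that a finite defining set of relators is
written in the \(\delta^ix\) with \(i\le n\).

Put \(A_j=\gen{\delta^iX\mid i\le j}\subset A\). These algebras are free,
and \(\delta A_n\subset A_{n+1}\). Form the linear extension
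\[
 \widetilde L=\pres{A_{n+1},z}{(y-\alpha(y))\cdot z-\delta y,\quad
 y\text{ in a basis of }A_n}.
\]
It maps to \(L\) by \(z\mapsto t\). The subspace \(A_{n+1}+kz\) is
\(A_n\)-stable and embeds in \(L\), so the displayed relations hold for all
\(y\in A_n\). Hence \(\Phi\to\widetilde L\) is onto and kills the relators.
Thus \(\widetilde L\cong L\), and Theorem~\ref{thm:linear} applies.
\end{proof}

\section{The tower}

\begin{theorem}\label{thm:positive}
A finitely generated positive algebra \(L\) is free.
\end{theorem}

\begin{proof}
We go up the tower in four steps and come down in the fifth.

\step{1. Residual nilpotence.}
We follow the proof of Cohn's intersection theorem \cite{Cohn}. Put
\(J=\bigcap I^j\). The ideal \(I\) is finitely generated and projective as
a right module, and every right-linear map \(I\to H\) sends \(I^{j+1}\)
into \(I^j\). A dual basis therefore shows that \(J=IJ\). Since \(J\) is
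projective and \(L\) is positive, \(J=0\).

\step{2. A deep ideal.}
Choose a dual basis for the left module \(I\), so that
\(v=\sum_lc_l(v)v_l\) for all \(v\in I\). Then
\[
 \omega(c_i,c_j)(x)=\sum_l\Delta(c_l(x))\,w_{ijl},\qquad
 w_{ijl}=\omega(c_i,c_j)(v_l).
 \tag{4.1}
\]
Let \(H_\mu\) be the filtration by word length in a finite generating set
of \(L\). Choose \(n\) that bounds the lengths of the \(v_l\) and the total
lengths of the \(w_{ijl}\). Choose \(e\) with \(H_{2n}\cap I^e=0\), and put
\(R=L\cap I^e\). This is an ideal of finite codimension.

Choose an ordered basis of \(L\) modulo \(R\), adapted to the filtration
\(R+(L\cap H_\mu)\), with the elements of weight \(\mu\) lying in
\(H_\mu\). The restricted PBW monomials \(s\) in this basis form a basis of
\(H\) as a left \(\uu(R)\)-module. Let \(|s|\) be the weight of \(s\). The
spaces
\[
 \mathcal F_\mu=\bigoplus_{|s|\le\mu}\uu(R)\,s
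\]
form a bialgebra filtration, and \(H_\mu\subset\mathcal F_\mu\). Since
\(H_{2n}\) embeds in \(H/RH\), it is the \(k\)-span of the \(s\) with
\(|s|\le2n\).

For \(x\in R\), write \(c_l(x)=\sum_sc_{l,s}(x)s\). The \(c_{l,s}\) are
cocycles of \(R\). Let \(B_\mu\) be the common kernel of those with
\(|s|>\mu\). For large \(\mu\) we have \(B_\mu=R\).

\step{3. The algebra \(B_n\) is zero.}
If \(x\in B_n\), then \(x=\sum c_{l,s}(x)\,sv_l\), with \(|s|\le n\). Each
\(sv_l\) lies in \(H_{2n}\cap I\), so it is a \(k\)-linear combination of
monomials different from \(1\). But \(x\in\uu(R)\cdot1\). Hence \(x=0\).

\step{4. The algebra \(R\) is free.}
Let \(\mu>n\), \(x\in B_\mu\), \(|s|=\mu\) and \(|s'|\ge\mu\). We compute
the coefficient of \(s\otimes s'\) in \(\omega(c_i,c_j)(x)\). By (1.2),
\[
 (1\otimes c_j)\Delta c_i(x)=\sum_{|s_0|\le\mu}
 \Bigl(\bigl((1\otimes c_j)\Delta c_{i,s_0}(x)\bigr)(s_0\otimes1)
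 +\Delta(c_{i,s_0}(x))\,(1\otimes c_j)\Delta s_0\Bigr).
\]
Since \(c_j(1)=0\), the second summand lies in
\(\mathcal F_{\mu-1}\otimes H\) and does not contribute. The other half of
\(\omega\) is treated symmetrically. So the coefficient is
\(\omega(c_{i,s},c_{j,s'})(x)\). By (4.1), \(\omega(c_i,c_j)(x)\) has total
weight at most \(\mu+n<2\mu\). Therefore
\[
 \omega(c_{i,s},c_{j,s'})(x)=0.
 \tag{4.2}
\]

Number the cocycles \(c_{i,s}\) with \(|s|=\mu\) as \(d_1,\ldots,d_r\). Let
\(K_a\) be the common kernel of \(d_1,\ldots,d_a\) in \(B_\mu\), so that
\(K_0=B_\mu\) and \(K_r=B_{\mu-1}\). Let \(x\in K_a\), and let \(d\) be any
of the cocycles \(c_{j,s'}\) that define \(K_a\) in \(R\). Then (4.2) reads
\((1\otimes d)\Delta d_{a+1}(x)=0\). By (1.3),
\(d_{a+1}(x)\in\uu(K_a)\). So \(d_{a+1}\) is a cocycle of \(K_a\). It is
flat by (4.2), and its kernel is \(K_{a+1}\). Starting from \(B_n=0\) and
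applying Lemma~\ref{lem:flat}(iii) repeatedly, we find that \(R\) is free.

\step{5. The descent.}
Refine the series \(L\cap I^j\) to a chain from \(R\) to \(L\) whose
quotients are one-dimensional with zero \(p\)-map. Let \(N\subset N_1\) be
consecutive terms, with \(N\) free. Both are finitely generated, so
\(N_1\) is finitely presented. By Lemma~\ref{lem:ab}(ii), the map
\(N_1\to N_1/N\) factors through a surjection onto a free algebra
\(\gen t\) of rank one. Its kernel lies in \(N\), so it is free. By
Corollary~\ref{cor:descent}, \(N_1\) is free.
\end{proof}

Finite generation is removed by a transfinite argument, as in Swan's proof
for groups \cite{Swan}.

\begin{proposition}\label{prop:local}
A locally free algebra \(L\) with \(\cd L\le1\) is free.
\end{proposition}

\begin{proof}
A finitely generated projective module is induced from a finitely generated
subalgebra, so it is free. Hence \(L\) is positive.

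\step{1. Adding one element.}
Let \(K\) be closed and free, and let \(K_1\) be the closure of
\(K\cup\{x\}\). Write \(HK_1=HK\oplus P\), with \(P\) finitely generated
and projective. Choose a finite \(X\subset K_1\) with \(P\subset HX\). Then
choose a finitely generated \(A_0\subset K\) such that \(HA_0\) contains
the \(HK\)-components of \(X\). The algebra \(A=\gen{A_0,X}\) is free, and
\(HA=HA_0\oplus P\). So \(A_0\) is closed in \(A\), and \(A=A_0*F\) by
Corollary~\ref{cor:factor}.

It follows that \(HK_1=HK\oplus HF\). Hence \(K*F\to K_1\) is onto. Its
kernel \(J\) satisfies
\[
 I_J/I_J^2=\ker\bigl(\uu(K_1)\otimes_{\uu(K*F)}I_{K*F}\to I_{K_1}\bigr)=0.
\]
Since \(J\) is free, \(J=0\). Thus \(K_1=K*F\).

\step{2. Exhaustion.}
Write \(I=\bigoplus P_i\), with \(P_i\) finitely generated. Call \(K\)
\emph{adapted} if \(HK\) is the sum of some of the \(P_i\). Adapted
subalgebras are closed, and the union of a chain of them is adapted.

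Let \(K\ne L\) be adapted and free. Adjoin an element outside \(K\). It
involves finitely many \(P_i\), and these lie in a left ideal generated by
finitely many elements of \(L\). Adjoin those elements and repeat. We
obtain an adapted \(K_\infty\supsetneq K\), countably generated over
\(K\). Closures of subsets of \(K_\infty\) stay in \(K_\infty\). So
countably many applications of Step~1 extend any basis of \(K\) to a basis
of \(K_\infty\). Zorn's lemma finishes the proof.
\end{proof}

\section{Tori and the main theorems}

Suppose that \(k\) is algebraically closed and that \(L\) is finitely
generated with \(\cd L\le1\). The set
\[
 \mathcal T(L)=\{h\in L\mid h^{[p]}-h\in[L,L]\}
\]
is an \(\mathbb F_p\)-vector space, and \(\mathcal T(A)\subset\mathcal
T(L)\) for every subalgebra \(A\). We claim that
\[
 \mathcal T(L)\xrightarrow{\ \cong\ }\{h\in L_\ab\mid h^{[p]}=h\}.
 \tag{5.1}
\]
By Lemma~\ref{lem:ab}(iii), \(\uu(L')=U([L,L])\). If \(0\ne h\in L'\), then
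\(h^{[p]}-h\) has PBW degree greater than one. So the map is injective.
Suppose that \(h^{[p]}-h\in L'\) has degree greater than one. Write it as
\(y+v^{[p]}\), with \(y\in[L,L]\) and \(v\in L'\) of smaller degree.
Replacing \(h\) by \(h-v\) replaces it by an element of \(v+[L,L]\). So the
map is onto. In particular, \(\dim_{\mathbb F_p}\mathcal T(L)\) is the
dimension of the torus in Lemma~\ref{lem:ab}(ii).

\begin{theorem}\label{thm:main}
A restricted Lie algebra \(L\) over a perfect field is free if and only if
\(\cd L\le1\) and \(L\otimes\bar k\) has no toral element.
\end{theorem}

\begin{proof}
The conditions are clearly necessary. For the converse we may assume, by
Proposition~\ref{prop:local}, that \(L\) is finitely generated. By
Theorem~\ref{thm:positive} it suffices to show that \(L\) is positive, and
this can be checked over \(\bar k\). So let \(k=\bar k\), and put
\(d=\dim\mathcal T(L)\). Let \(N\) be the kernel of a projection of \(L\)
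onto the torus in \(L_\ab\). By Lemma~\ref{lem:ab}(iii), \(N\) is positive,
hence free. This settles the case \(d=0\).

\step{1. The case \(d=1\).}
Let \(h\) span \(\mathcal T(L)\), and let \(N\) now be any ideal with
\(L=N\oplus kh\). Then \(N/L'\) is free over \(k[\varphi]\). So \(N\) is
free of finite rank, and \(L\) is finitely presented. The element
\(w=h^{[p]}-h\) of \(N\) is nonzero. We show that \(L\) is free by
induction on the largest \(e\) with \(w\in I_N^e\).

On the free \(k[\varphi]\)-module \(N_\ab\), the operator \(\ad h\)
satisfies \((\ad h)^p=\ad h\) and kills \(\varphi N_\ab\). So it is
diagonalizable, and its image \(V\) embeds in \(N_\ab/\varphi N_\ab\). The
quotient \(N_\ab/k[\varphi]V=N/L'\) is free. Hence an eigenbasis of \(V\)
extends to a \(k[\varphi]\)-basis \(t_1,\ldots,t_r\) of \(N_\ab\)
consisting of eigenvectors. The image of \(w\) lies in \(V\) and is killed
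by \(\ad h\), so it is zero. Therefore \(L/N'=N_\ab\rtimes kh\).

The class of \(w\) in \(I_N^e/I_N^{e+1}\) is a nonzero noncommutative
polynomial in the \(t_i\). Say that it involves \(t_1\). Let \(A\) be the
preimage in \(L\) of \(kh+\sum_{i>1}k[\varphi]t_i\), and let \(t\in N\)
lift \(t_1\). Then \(L=A\oplus\gen t\) and \([A,t]\subset A+kt\).

Let \(B\subset A\) be finitely generated. If \(\mathcal T(B)=0\), then
\(B\) is free. Otherwise \(\mathcal T(B)=\mathbb F_ph\) and
\(B=(B\cap N)\oplus kh\). Modulo \(I_N^2\), the algebra \(B\cap N\) lies in
the span of the \(t_i\) with \(i>1\). So \(w\notin I_{B\cap N}^{\,e}\), and
\(B\) is free by induction. Thus \(A\) is locally free, and \(L\) is free
by Corollary~\ref{cor:descent}.

\step{2. The case \(d\ge2\).}
Let \(P\ne0\) be a finitely generated projective module. The space
\(P/I_NP\) has finite dimension \(D>0\). As a module over the torus
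\(L/N\), it is a sum of weight spaces \(P_\lambda\), indexed by the linear
forms \(\lambda:\mathcal T(L)\to\mathbb F_p\). We have \(P_0=P/IP\).

For a line \(S\subset\mathcal T(L)\), put \(L_S=N+kS\). Then
\(\mathcal T(L_S)\subset S\), so \(L_S\) is free by the previous cases.
Hence \(P\) is free over \(\uu(L_S)\), which has rank \(p\) over
\(\uu(N)\). This gives
\(\sum_{\lambda(S)=0}\dim P_\lambda=D/p\). Summing over all lines, we get
\[
 \frac{p^{d-1}-1}{p-1}\,D+p^{d-1}\dim P_0
 =\frac{p^d-1}{p-1}\cdot\frac Dp.
\]
So \(\dim P_0=D/p^d>0\), and \(L\) is positive.
\end{proof}

\begin{theorem}\label{thm:tori}
Let \(L\) be a finitely generated restricted Lie algebra over an
algebraically closed field. Then \(\cd L\le1\) if and only if
\[
 L\cong(\cdots((F\rtimes kh_1)\rtimes kh_2)\cdots)\rtimes kh_n,
\]
where \(F\) is free, \(n\ge0\), and the \(h_i\) are toral.
\end{theorem}

\begin{proof}
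The ring \(\uu(kh_i)\) is semisimple. So these algebras have \(\cd\le1\) by
the Hochschild--Serre spectral sequence. Conversely, let \(\cd L\le1\). If
\(L\) has no toral element, it is free by Theorem~\ref{thm:main}. If \(h\)
is toral, its image in \(L_\ab\) is nonzero by (5.1). It spans a direct
summand, by Lemma~\ref{lem:ab}(ii). So \(L=L_1\rtimes kh\). The ideal
\(L_1\) is finitely generated, and
\(\mathcal T(L_1)\subsetneq\mathcal T(L)\). Induction completes the proof.
\end{proof}

\begin{remark}
Theorem~\ref{thm:main} fails over every imperfect field. Take
\(a\in k\setminus k^p\), and let \(L\) be the abelian algebra with
generators \(x,y\) and relation \(y^{[p]}=x+ax^{[p]}\). Then \(\uu(L)\) is
one of Russell's forms of the affine line \cite{Russell}. Over \(\bar k\)
the algebra is free on \(y-a^{1/p}x\), so \(\cd L=1\). If it were free over
\(k\), comparing leading coefficients in the relation would give
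\(a\in k^p\).

Theorem~\ref{thm:tori} fails without finite generation. For a torus of
countably infinite dimension, \(I\) is generated by a sequence of
orthogonal idempotents, so it is projective.
\end{remark}

\section{Ordinary Lie algebras}

\begin{theorem}\label{thm:ordinary}
Let \(\mathfrak g\) be a Lie algebra over a perfect field of characteristic
\(p>0\). Then \(\cd\mathfrak g\le1\) if and only if \(U(\mathfrak g)\) is a
free associative algebra. The finitely generated \(\mathfrak g\) with this
property are exactly the Lie algebras
\[
 [F,F]\oplus k(x_1+f_1)\oplus\cdots\oplus k(x_n+f_n),\qquad f_i\in F',
 \tag{6.1}
\]
where \(F\) is the free restricted Lie algebra on \(x_1,\ldots,x_n\).
\end{theorem}

\begin{proof}
Free associative algebras are hereditary. Conversely, let
\(\cd\mathfrak g\le1\). We have
\(U(\mathfrak g)=\uu(\widehat{\mathfrak g})\), and this ring remains a
domain over \(\bar k\). A toral element would give the zero product
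\(h(h^{p-1}-1)\). So \(\widehat{\mathfrak g}\) is free by
Theorem~\ref{thm:main}, and \(U(\mathfrak g)\) is a free associative
algebra.

Let \(\mathfrak g\) be finitely generated, and put
\(F=\widehat{\mathfrak g}\). Then \([F,F]=[\mathfrak g,\mathfrak g]\), and
a basis of \(\mathfrak g/[\mathfrak g,\mathfrak g]\) is a
\(k[\varphi]\)-basis of \(F_\ab\). The group \(GL_n(k[\varphi])\) is
generated by elementary and diagonal matrices, and these lift to
automorphisms of \(F\). So \(\mathfrak g\) has the form (6.1) in a suitable
basis. Conversely, (6.1) has enveloping algebra \(\uu(F)\) by
Lemma~\ref{lem:ab}(iii). It is finitely generated because \(\uu(F)\) is.
\end{proof}

\begin{remark}
Take \(F\) free on \(x,y\), and put
\[
 \mathfrak g=[F,F]\oplus k\bigl(x+[x,y]^{[p]}\bigr)\oplus ky.
\]
For \(p>2\) this is essentially the example of \cite{MUZ}. The following
argument shows that it is not free for any \(p\), including \(p=2\). If it
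were free, it would have a basis congruent to \(x+[x,y]^{[p]},\,y\) modulo
\([F,F]\). This basis would define an automorphism of \(k\gen{x,y}\)
inducing the identity on \(k[x,y]\). By the theorem of Czerniakiewicz and
Makar-Limanov, such an automorphism is the identity
\cite[Chapter~6]{Cohn}. Then \([x,y]^{[p]}\in[F,F]\), contrary to
Lemma~\ref{lem:ab}(i).
\end{remark}

\end{document}
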